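\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\lra{\longrightarrow}
\def\Z{\mathbb{Z}}
\def\Zh{\widehat{\mathbb{Z}}}
\def\Q{\mathbb{Q}}
\def\Qb{\breve{\mathbb{Q}}_p}
\def\Qh{\widehat{\mathbb{Q}_p^\times}}
\def\F{\mathbb{F}}
\def\Fc{\overline{\mathbb{F}}_p}
\def\Cp{\mathbb{C}_p}
\def\W{\mathbb{W}}
\def\G{\mathbb{G}}
\def\Sn{\mathbb{S}_n}
\def\B{\mathbb{B}}
\def\HH{\mathbb{H}}
\def\m{\mathfrak{m}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\pic{\mathfrak{pic}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
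\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}
\title{The Brauer group of the $K(n)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $K(n)$-local Brauer group of the $K(n)$-local sphere when
$p$ is odd, $2p>n^2$ and $(p,n)\neq(3,2)$. It is $\Z/(2p-2)$ for $n=1$
and $\Z/(2p^n-2)\oplus\Z_p^2$ for $n\geq2$, and it is generated by cyclic
algebras made from $v_n$-self maps. For all odd primes and all heights the
same answer holds up to a summand which is a $p$-group of finite exponent,
and this summand is non-trivial for $n=p-1$. At the prime $2$ we determine
the relative Brauer group up to a summand of finite exponent.
\end{abstract}

\maketitle

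\section*{Introduction}

Brauer groups of commutative $S$-algebras, together with their Bousfield
local variants, were introduced by Baker, Richter and Szymik~\cite{BRS}.
The last theorem of their paper states that the $K(n)$-local Brauer group
$\Br_n$ of the $K(n)$-local sphere is non-trivial for $p>2$ and $n>1$. Our
aim is to compute this group.

Two parts of the problem have been studied since then. Hopkins and
Lurie~\cite{HL} described the $K(n)$-local Brauer group of a Lubin-Tate
spectrum at odd primes, and found it to be large. Following Gepner and
Lawson~\cite{GL}, Mor~\cite{Mor1} set up a descent spectral sequence which
bounds the subgroup of $\Br_n$ split by $E_n$. In~\cite{Mor2} he computed
this subgroup for $n=1$: it is $\Z/(p-1)$ for odd $p$ and $\Z/8\oplus\Z/4$
for $p=2$. To our knowledge the subgroup has not been computed for any
$n\geq2$, and the whole of $\Br_n$ has not been computed for any $n$. For
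Picard groups more is known. Barthel, Schlank, Stapleton and
Weinstein~\cite{BSSW2} determined the algebraic $K(n)$-local Picard group
at all heights, using the isomorphism between the Lubin-Tate and Drinfeld
towers as in their earlier work~\cite{BSSW1}.

Our main result is Theorem~\ref{thm:main}. For every odd prime it gives
\[
\Br_1\cong\Z/(2p-2),\qquad
\Br_n\cong\Z/(2p^n-2)\oplus\Z_p^2\oplus\kappa\quad(n\geq2),
\]
where $\kappa$ is a $p$-group of finite exponent that vanishes if $2p>n^2$
and $(p,n)\neq(3,2)$. This settles, for example, the heights $n\leq3$ at all
primes $p\geq5$. One might hope that $\kappa$ vanishes for all odd primes,
but we show that $\kappa\neq0$ whenever $n=p-1$. We do not compute
$\kappa$ for small primes. For $p=2$ we obtain a weaker result,
Theorem~\ref{thm:two}, which concerns only the classes split by Lubin-Tate
theory. It still shows that $\Br_n$ has elements of infinite order for all
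$p$ and all $n\geq2$.

In Section~\ref{sec:split} we prove that at odd primes every Azumaya algebra
over the $K(n)$-local sphere is split by the Lubin-Tate spectrum $E$ with
algebraically closed residue field. The argument is modelled on the use of
Milnor operations in~\cite{HL}, but it does not depend on the classification
given there. In Section~\ref{sec:descent} we recall the descent invariants
of a split algebra, and in Section~\ref{sec:cyclic} we construct cyclic
algebras which realize them.

Sections~\ref{sec:ball} to~\ref{sec:units} compute $H^2(\G,E_0^\times)$,
where $\G$ is the Morava stabilizer group. The idea of passing to Drinfeld's
symmetric space and applying the results of Colmez, Dospinescu and
Nizio{\l}~\cite{CDN} is taken from~\cite{BSSW2}, where $H^1$ is computed.
See also~\cite{Yi} for rational computations on the same stack. In degree
two there is a new obstacle, namely the Brauer group of the open ball. We
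control it by embedding its Tate module into a space of analytic functions.
Section~\ref{sec:main} contains the proofs of the main theorems.

\section{Splitting Azumaya algebras}\label{sec:split}

Fix a prime $p$ and a height $n\geq1$, and put $q=p^n$. Unless we say
otherwise, spectra, modules and smash products are $K(n)$-local. In
particular $S$ is the $K(n)$-local sphere. A spectrum $X$ is dualizable if
and only if $K(n)_*X$ is finite dimensional~\cite[theorem~8.6]{HSt}, and it
is faithful if and only if it is non-trivial.

Let $E=E_n^{\mathrm{nr}}$ be the Lubin-Tate spectrum of the Honda formal
group over $\Fc$. Thus
\[
E_*=E_0[u^{\pm1}],\qquad E_0=\W[[u_1,\dots,u_{n-1}]],\qquad
\W=W(\Fc),\qquad |u|=-2,
\]
and we write $\m$ for the maximal ideal of $E_0$. The map $S\to E$ is a
profinite Galois extension with group $\G=\Sn\rtimes\Zh$, where
$\Zh=\Gal(\Fc/\F_p)$; see~\cite{DH,Rognes,BR}. We need the subgroups
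\[
C=\F_q^\times\ \subseteq\ T=W(\F_q)^\times\ \subseteq\ \Sn.
\]
We use the standard coordinates. The group $C$ acts on $u$ by a faithful
character and fixes $v_i=u_iu^{1-p^i}$ and $v_n=u^{1-q}$. The origin
$u_1=\dots=u_{n-1}=0$ is the canonical lift. It is fixed by $T$, which acts
on the fibre of $E_{-2}$ there by the tautological character or its inverse,
according to conventions.

Let $R$ be a commutative $S$-algebra and put $\End_R(M)=F_R(M,M)$. As
in~\cite{BRS}, an $R$-algebra $A$ is \emph{Azumaya} if it is dualizable and
faithful and $A\wedge_RA^{\mathrm{o}}\to\End_R(A)$ is an equivalence. We
write $\Br(R)$ for the $K(n)$-local Brauer group, so that $\Br_n=\Br(S)$,
and $\Br(R'/R)$ for the kernel of $\Br(R)\to\Br(R')$. A
\emph{trivialization} of $A$ is an $A$-module $M$, dualizable and faithful
over $R$, for which $A\to\End_R(M)$ is an equivalence. By Morita theory,
$[A]=0$ if and only if $A$ has a trivialization, if and only if the
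categories of $A$-modules and $R$-modules are $R$-linearly equivalent. Two
trivializations differ by an invertible $R$-module.
See~\cite[section~2]{BRS} and~\cite{HL}.

The following realization lemma is well known; compare~\cite{BKS}. Here
modules are not localized.

\begin{lem}\label{lem:real}
Let $B$ be an associative ring spectrum and $V$ a graded $\pi_*B$-module
with $\Ext^{k+2}_{\pi_*B}(\Sigma^kV,V)=0$ for all $k\geq1$. Then
$V\cong\pi_*N$ for some $B$-module $N$.
\end{lem}
\begin{proof}
Choose a free resolution $P_\bullet\to V$, with syzygies
$\Omega^{k+1}V=\Ker(P_k\to P_{k-1})$, and realize each $P_k$ by a free
$B$-module. Let $Y_1$ be the cofibre of $P_1\to P_0$. Suppose that we have
$Y_k$ with an exact sequence
\[
0\lra V\lra\pi_*Y_k\lra\Sigma^k\Omega^{k+1}V\lra0,
\]
as we do for $k=1$. The sequence splits by hypothesis. A splitting gives a
map $\Sigma^kP_{k+1}\to Y_k$, whose cofibre $Y_{k+1}$ has the corresponding
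exact sequence. The colimit of the $Y_k$ has homotopy $V$.
\end{proof}

\begin{thm}\label{thm:split}
If $p$ is odd, then $\Br(E^{hC})=0$. In particular, $\Br(S)=\Br(E/S)$.
\end{thm}
\begin{proof}
Put $R=E^{hC}$. The graded ring $\pi_*R$ is the completion of
$\W[v_1,\dots,v_{n-1},v_n^{\pm1}]$ at the regular sequence
$v_0=p,v_1,\dots,v_{n-1}$. It is concentrated in degrees divisible by
$2(p-1)$, and hence by $4$. Let $K$ be the quotient of $R$ by this sequence,
so that $K_*=\Fc[v_n^{\pm1}]$. By~\cite[theorem~2.6 and section~4]{St},
$K$ is a homotopy commutative $R$-ring spectrum, and $\pi_*\End_R(K)$ is an
exterior algebra over $K_*$ on derivations $Q_0,\dots,Q_{n-1}$, with $Q_i$
in degree $-|v_i|-1$.

Let $A$ be Azumaya over $R$. By the K\"unneth formula,
$\bar A=\pi_*(K\wedge_RA)$ is a graded central simple $K_*$-algebra, where
centres are formed with the usual signs; compare~\cite[theorem~8.1]{BRS}.
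So $\bar A=\End_\Delta(V)$ for a graded division algebra $\Delta$. As $\Fc$
is algebraically closed, $\Delta=\Fc[t^{\pm1}]$ for a homogeneous element
$t$. The element $t^2$ is even and central, so it lies in $K_*$ and its
degree is divisible by $4$. Then $t$ is even and central as well. Hence
$\Delta=K_*$ and $\bar A=\End_{K_*}(V)$.

Now consider $B=\End_R(K)\wedge_RA$. The multiplication of $K$ makes
$\pi_*B$ a free left $\bar A$-module on the exterior monomials in the $Q_i$.
Since $Q_i$ is a derivation, the graded commutator $[Q_i,x]$ is $Q_i(x)$ for
$x\in\bar A$. Every derivation of $\End_{K_*}(V)$ is inner, so there are
$a_i\in\bar A$ such that $Q_i'=Q_i-a_i$ commutes with $\bar A$. The
commutators $[Q_i',Q_j']$ lie in $\bar A$ and commute with $\bar A$, so they
lie in $K_*$. Their degrees are congruent to $2$ modulo $4$, so they vanish.
As $p$ is odd, this gives
\[
\pi_*B\cong\End_{K_*}(V)\otimes_{K_*}\Lambda_{K_*}(Q'_0,\dots,Q'_{n-1}).
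\]
Let the $Q'_i$ act on $V$ by zero. The groups
$\Ext^s_{\pi_*B}(\Sigma^tV,V)$ form a polynomial algebra over $K_*$ on
classes with $(s,t)=(1,|v_i|+1)$, and so they vanish unless $4$ divides
$t-s$. Lemma~\ref{lem:real} provides a $B$-module $N$ with $\pi_*N\cong V$.
It is $K(n)$-local because it is a $K$-module spectrum.

Define the $A$-module $M=F_{\End_R(K)}(K,N)$. Since $K$ is a finite
$R$-module, we have $\End_R(K)\simeq K\wedge_RF_R(K,R)$, and therefore
evaluation is an equivalence $K\wedge_RM\to N$. So
$\pi_*(K\wedge_RM)\cong V$ as an $\bar A$-module. As $M$ is complete,
Nakayama's lemma shows that $\pi_*M$ is finitely generated over the regular
ring $\pi_*R$. Thus $M$ is dualizable, and it is faithful because $V\neq0$.
On $K$-homology the map $A\to\End_R(M)$ induces the isomorphism
$\bar A\to\End_{K_*}(V)$, so $M$ is a trivialization.
\end{proof}

\section{Galois descent}\label{sec:descent}

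In this section $p$ is arbitrary. Cohomology of topological groups is
continuous unless we say otherwise. The next result adapts the descent
theory of~\cite{GL} and~\cite[section~5]{Mor1} to the residue field $\Fc$.

\begin{prop}\label{prop:descent}
There are homomorphisms
\[
w_1\colon\Br(E/S)\lra H^1(\G,\Z/2),\qquad
w_2\colon\Ker w_1\lra H^2(\G,E_0^\times)
\]
for which $\kappa=\Ker w_2$ is a $p$-group of finite exponent. If $p$ is
odd, $2p>n^2$ and $(p,n)\neq(3,2)$, then $\kappa=0$.
\end{prop}
\begin{proof}
Let $E^{[s]}$ be the $(s+1)$-fold smash power of $E$, so that
$\pi_*E^{[s]}=\Map(\G^s,E_*)$. The extension $S\to E_n$ is
descendable~\cite[proposition~10.10]{Mathew}, and $E_n$ is the fibre of a
self-map of $E$, so $S\to E$ is descendable. Hence, for any algebra $A$, the
category of $A$-modules is the totalization of the categories of
$E^{[\bullet]}\wedge A$-modules. If $E$ splits $A$, the latter categories
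are all trivial, and they define a point of the totalization of the
deloopings of the Picard spaces of $E^{[\bullet]}$. We get a homomorphism
\[
\Br(E/S)\lra\pi_{-1}\Tot\pic(E^{[\bullet]}).
\]
It is injective, because compatible trivializations of these categories
totalize to a trivialization of the category of $A$-modules.

The reduction modulo $\m$ of an invertible $E^{[s]}$-module has homotopy
groups which are invertible over the absolutely flat graded ring
$\Map(\G^s,E_*/\m)$. Locally on $\G^s$ it is therefore free on one
generator, and this generator lifts to the module. So
$\Pic(E^{[s]})=\Map(\G^s,\Z/2)$. In stem $-1$, the Bousfield-Kan spectral
sequence thus starts with
\[
H^1(\G,\Z/2),\qquad H^2(\G,E_0^\times),\qquad H^s(\G,E_{s-2})\quad(s\geq3).
\]
Nothing hits the first two groups, since the generator of
$H^0(\G,\Z/2)$ is realized by $S^1$. This defines $w_1$ and $w_2$.

By descendability, the spectral sequence for $\Tot E^{[\bullet]}$ has a
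horizontal vanishing line on some page $\mathrm{E}_r$. For $t\geq2$ the
truncations $\tau_{[t,2t-2]}$ of $\pic(R)$ and $\Sigma R$ are naturally
equivalent~\cite[section~5.2]{MS}. So the terms $\mathrm{E}_r^{s,t}$ of our
spectral sequence agree with the additive ones, up to a shift, when $t$ is
large. It follows that $\mathrm{E}_r^{s,s-1}=0$ for large $s$. Each group in
stem $0$ then supports only finitely many differentials, so we have complete
convergence in stem $-1$. Hence $\kappa$ has a finite filtration by
subquotients of the groups $H^s(\G,E_{s-2})$ with $s\geq3$.

A central element $z\in\Z_p^\times\subseteq\G$ acts on $E_{2k}$ by
$z^{\pm k}$ and acts trivially on cohomology. For $k\neq0$ the
$\Z_p$-module $H^s(\G,E_{2k})$ is therefore killed by a power of $p$, and it
is zero unless $p-1$ divides $k$. So only $s\geq2p$ can contribute to
$\kappa$. Under the last hypothesis $p-1$ does not divide $n$. Then $\Sn$
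has $p$-cohomological dimension $n^2$, and
$H^s(\G,E_t)=H^s(\Sn,\pi_tE_n)^{\Gal(\F_q/\F_p)}$ vanishes for $s>n^2$.
\end{proof}

Explicitly, let $M$ be a trivialization of $E\wedge A$. For each $g\in\G$
there is an $A$-linear, $g$-semilinear equivalence
$\varphi_g\colon M\to\Sigma^{\varepsilon(g)}M$ with a unique
$\varepsilon(g)\in\Z/2$, and $w_1(A)=\varepsilon$. If $\varepsilon=0$, we
can choose the $\varphi_g$ to form a continuous family, that is, an
equivalence between the two base changes of $M$ to $E^{[1]}$. Then
$\varphi_g\varphi_h$ is homotopic to $\varphi_{gh}$ times a unit, as an
$A$-linear map. These units form a cocycle which represents $w_2(A)$, up to
a universal sign.

\section{Cyclic algebras}\label{sec:cyclic}

The cyclic algebras of~\cite[section~4]{BRS} and~\cite[section~4]{Mor2} are
formed from a finite Galois extension and a strict unit. We use a procyclic
extension and an invertible spectrum instead, so that no strictness is
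needed. For a related use of $\Z_p$-extensions see~\cite[section~4.1]{Mor2}.

Let $\Gamma$ be $\Zh$ or $\Z_p$, and let $\eta\colon\G\to\Gamma$ be a
continuous surjective homomorphism. Put $S_\eta=E^{h\Ker\eta}$, and let
$\psi$ denote the action of $1\in\Gamma$ on it.

\begin{defn}
Let $L$ be an invertible spectrum. An Azumaya $S$-algebra $A$ has
\emph{type} $(\eta,L)$ if $S_\eta\wedge A$ has a trivialization $M$ with an
$A$-linear, $\psi$-semilinear equivalence $\tau\colon M\to M\wedge L$.
\end{defn}

Such an algebra is split by $E$. The smash product of algebras of types
$(\eta,L)$ and $(\eta,L')$ has type $(\eta,L\wedge L')$. We call $L$ even or
odd according to the degrees in which $E_*L$ is concentrated.

\begin{prop}\label{prop:cyclic}
There is an Azumaya algebra of type $(\eta,L)$ in each of the following
cases:
\begin{enumerate}
\item $\Gamma=\Zh$ and $L=S^1$;
\item $\Gamma=\Z_p$ and $L=S^{2(q-1)}$;
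\item $\Gamma=\Z_p$ and $L$ is even and has $p$-power order in $\Pic(S)$.
\end{enumerate}
\end{prop}
\begin{proof}
We first find a non-trivial dualizable $Y$ and an equivalence
$s\colon Y\to Y\wedge L^N$ with $N\geq1$. In cases (1) and (2), let $Y$ be
the localization of a finite complex of type $n$. By the periodicity
theorem~\cite{HSm} it has a self-map inducing multiplication by $v_n^{p^k}$
for some $k$, and we let $s$ be the inverse of this map. So $N=2(q-1)p^k$ in
case (1) and $N=p^k$ in case (2). In case (3), take $Y=S$ and let $N$ be the
order of $L$.

Put $X=\bigvee_{i=0}^{N-1}Y\wedge L^i$. Define an equivalence
$t\colon X\to X\wedge L$ by $s$ on the summand $i=0$ and by the identity on
the other summands. Conjugation by $t$ is an algebra automorphism $\theta$
of $\End_S(X)\simeq\End_S(X\wedge L)$. It has finite order on
$K(n)_*\End_S(X)$, because these groups are finite and periodic. In cases
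(2) and (3) the map $t^N$ acts on $K(n)_*X$ as a scalar, so this order is a
power of $p$. In all cases the action of $\theta$ on homology extends to a
continuous action of $\Gamma$.

Let $A$ be the homotopy equalizer, in associative algebras, of the identity
and $\psi\wedge\theta$ on $S_\eta\wedge\End_S(X)$. We claim that the algebra
map
\begin{equation}\label{eqn:cyc}
S_\eta\wedge A\lra S_\eta\wedge\End_S(X)
\end{equation}
is an equivalence. Put $V=K(n)_*(S_\eta\wedge\End_S(X))$. Since
$S_\eta\wedge S_\eta\simeq\Map(\Gamma,S_\eta)$, the homology of
$S_\eta\wedge S_\eta\wedge\End_S(X)$ consists of the locally constant
functions $f\colon\Gamma\to V$. The map $1\wedge\psi\wedge\theta$ sends $f$
to $\theta f(-+1)$. Replacing $f(\gamma)$ by $\theta^\gamma f(\gamma)$ turns
this into translation. Translation minus the identity is surjective, and its
kernel consists of the constants. This proves the claim.

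It follows that $K(n)_*A$ is finite dimensional and non-zero, so $A$ is
dualizable and faithful. The remaining Azumaya condition can be checked
after the faithful base change to $S_\eta$, where it holds
by~\eqref{eqn:cyc}. Finally, $M=S_\eta\wedge X$ is a trivialization, and
$\tau=\psi\wedge t$ is $A$-linear by the definition of $A$.
\end{proof}

For even $L$, let $[L]\in H^1(\G,E_0^\times)$ be the class of the
equivariant line $E_0L$. The group $E_0^\times=\Fc^\times\times(1+\m)$ is a
topological $\Zh$-module, and $1+\m$ is a $\Z_p$-module.

\begin{prop}\label{prop:symbol}
Let $A$ have type $(\eta,L)$.
\begin{enumerate}
\item If $\Gamma=\Zh$ and $L$ is odd, then $w_1(A)$ is $\eta$ modulo $2$.
\item Let $L$ be even, and if $\Gamma=\Z_p$ assume that
$[L]\in H^1(\G,1+\m)$. Then $w_1(A)=0$ and $w_2(A)=\pm\eta\cup[L]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $H=\Ker\eta$ and $\G'=\eta^{-1}(\Z)$, topologized so that $H$ is open.
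Put $M_E=E\wedge_{S_\eta}M$. The iterates of $\tau$ give $A$-linear,
$g$-semilinear equivalences
\[
\tau_g\colon M_E\lra M_E\wedge L^{\eta(g)}\qquad(g\in\G'),
\]
which form a continuous family on each coset of $H$. As $\G'$ is dense in
$\G$, the claims about $w_1$ follow.

Let $L$ be even, and let $e$ be a basis of $E_0L$, with
$g(e)=\lambda_ge$. We have $\tau_g\tau_h\simeq\tau_{gh}$, so the
self-equivalences $\varphi_g=e^{-\eta(g)}\tau_g$ of $M_E$ satisfy
\[
\varphi_g\varphi_h\simeq\lambda_g^{-\eta(h)}\varphi_{gh}.
\]
Thus $w_2(A)$ and $\pm\eta\cup[L]$ have the same restriction to $\G'$.

It remains to see that restriction to $\G'$ is injective. Let $U$ be a
discrete torsion $\G$-module, assumed $p$-primary if $\Gamma=\Z_p$. Then
$R\Gamma(\G,U)$ and $R\Gamma(\G',U)$ are both the fibre of $\psi-1$ on
$R\Gamma(H,U)$. Passing to the limit deals with the coefficients $1+\m$, and
with $\Fc^\times$ if $\Gamma=\Zh$. For $\Gamma=\Z_p$ and coefficients
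$\Fc^\times$, the restriction to $H$ is already injective, as $\Gamma$ is a
pro-$p$ group.
\end{proof}

We write $\omega=[S^2]$, and $\bar\omega$ and $\omega_p$ for its components
in $H^1(\G,\Fc^\times)$ and $H^1(\G,1+\m)$. Note that $(q-1)\bar\omega=0$.
Let $\chi\colon\G\to\Zh$ be the projection; we use the same letter for its
$p$-part. Let $\zeta\colon\G\to\Z_p$ be zero on $\Zh$ and equal to the
logarithm of the reduced norm on $\Sn$, scaled so as to be surjective. It is
already surjective on $T$. The characters $\chi$ and $\zeta$ form a basis of
$\Hom(\G,\Z_p)$.

\section{The generic fibre of Lubin-Tate space}\label{sec:ball}

In this section and the next we assume $n\geq2$. Put $\Qb=\W[1/p]$. The
generic fibre $\B$ of $\operatorname{Spf}E_0$ is the open unit ball of
dimension $n-1$ over $\Qb$. Let $\HH$ be Drinfeld's symmetric space over
$\Q_p$, the complement of the rational hyperplanes in $\mathbb{P}^{n-1}$.
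The isomorphism between the two towers, due to Faltings and
Scholze--Weinstein, gives an isomorphism of stacks in diamonds over $\Q_p$,
\begin{equation}\label{eqn:towers}
\cX:=[\B/\G]\cong[\HH/\GL_n(\Z_p)];
\end{equation}
see~\cite[section~1.2]{BSSW2}. We shall compute $H^3(\cX,\Z_p(1))$ from both
sides.

The index $m$ will run through the positive integers prime to $p$. Suppose
that a profinite group $G$ acts on a rigid space $Y$ which is the increasing
union of stable affinoids $Y_m$. The complexes $R\Gamma(Y_m,\mu_{p^m})$ form
an object $\cC(Y)$ in the derived category of towers of discrete
$G$-modules. Let $h^b(Y)$ be its cohomology towers, and let $H^a(G,-)$ be
the derived functors of $\lim(-)^G$, as in~\cite{Jannsen}. These functors
invert pro-isomorphisms. On a tower with surjective transition maps they
give the continuous cohomology of the limit, and we identify such a tower
with its limit. Since \'etale cohomology of quasi-compact quasi-separated
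diamonds satisfies $v$-descent and commutes with cofiltered
limits~\cite[section~14]{Scholze}, we have
\[
R\Gamma([Y/G],\Z_p(1))=R\Gamma(G,\cC(Y)).
\]
This gives a spectral sequence
\begin{equation}\label{eqn:ss}
H^a(G,h^b(Y))\Longrightarrow H^{a+b}([Y/G],\Z_p(1)),
\end{equation}
which is a module over the analogous one with coefficients $\Z_p$.

For $Y=\B$ we use the $\G$-stable closed balls
$\B_m=\{|u_i|\leq|p|^{1/m}\}$. We write $(f)$ for the Kummer class of a unit
$f$, and $y\in H^1(\Q_p,\Z_p)$ for the logarithm of the cyclotomic
character, scaled so as to be surjective.

\begin{lem}\label{lem:h1}
The tower $h^0(\B)$ is pro-zero, and $(a,f)\mapsto a(p)+(f)$ is a
pro-isomorphism $\Z_p\times(1+\m)\to h^1(\B)$.
\end{lem}
\begin{proof}
The first claim holds because $\Qb$ has only finitely many roots of unity of
$p$-power order. After adjoining $p^{1/m}$, the ball $\B_m$ becomes a unit
polydisc, which has trivial Picard group. So $\Pic(\B_m)$ is killed by $m$,
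and $h^1(\B)_m=\cO(\B_m)^\times/p^m$. For large $k$ the elements of
$1+\m^k$ are $p^m$-th powers on $\B_m$, so we have a map of pro-objects.

A unit on $\B_{m'}$ is a constant times a series $1+\sum_{i\neq0}a_iu^i$ in
$u_1,\dots,u_{n-1}$ with $|a_i|<|p|^{-|i|/m'}$. The valuation of $\Qb$ is
discrete, so $a_i\in\W$ for $|i|\leq m'$. The remaining terms have norm at
most $|p|^{m'/m-1}$ on $\B_m$. If $m'$ is large compared with $m$, then on
$\B_m$ the unit is thus a $p^m$-th power times an element of
$E_0[1/p]^\times=p^\Z\times\Fc^\times\times(1+\m)$. So our map is
pro-surjective.

Conversely, suppose that $p^af$ is a $p^m$-th power on $\B_m$, with $a\in\Z$
and $f\in1+\m$. Then $p^m$ divides $a$. The same estimate shows that $f$ is
congruent modulo $(u_1,\dots,u_{n-1})^{m+1}$ to the $p^m$-th power of an
element of $1+\m$. So $f\in1+\m^{m+1}$, and our map is pro-injective.
\end{proof}

Let $I$ be the absolute Galois group of $\Qb$. It has cohomological
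dimension one. We use Tate's theorem~\cite{Tate} in the form
\[
\Cp(-1)^I=0,\qquad H^1(I,\Cp\widehat\otimes V)=V\cdot y
\]
for Banach spaces $V$ over $\Qb$. We also use the theorem of Colmez and
Nizio{\l}~\cite{CN} that there is a Galois equivariant isomorphism
$H^2_{\text{pro\'et}}(\B_{\Cp},\Q_p(2))\cong\Omega^2(\B_{\Cp})^{d=0}$.

\begin{lem}\label{lem:h2}
There is an injective $\Sn$-equivariant homomorphism
\[
\rho\colon\lim h^2(\B)\lra\cO(\B)/\Qb
\]
with $\rho(y\cup(f))=\pm\log f$ for $f\in1+\m$.
\end{lem}
\begin{proof}
Put $\cT_m=\lim_kH^2(\B_m,\mu_{p^k})$, so that $\lim h^2(\B)=\lim_m\cT_m$.
Since $\Pic(\B_m)$ is $p$-divisible, $\cT_m$ is the Tate module of
$H^2(\B_m,\mathbf{G}_{\mathrm{m}})$. In particular it is torsion-free. The
same holds for the corresponding group $\cT_{m,\Cp}$ over $\Cp$, which
therefore embeds in $H^2_{\text{pro\'et}}(\B_{m,\Cp},\Q_p(1))$.

Let $\alpha\in\lim_m\cT_m$, and lift it to $H^2(\B,\Z_p(1))$. Its image in
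\[
H^2_{\text{pro\'et}}(\B_{\Cp},\Q_p(1))\cong\Omega^2(\B_{\Cp})^{d=0}(-1)
\]
is $I$-invariant, and hence zero. So $\alpha$ vanishes in every
$\cT_{m,\Cp}$.

Put $U_m=\cO(\B_{m,\Cp})^\times/\Cp^\times$, with $p$-completion
$\widehat U_m$. As $I$ has cohomological dimension one, the kernel of
$H^2(\B_m,\mu_{p^k})\to H^2(\B_{m,\Cp},\mu_{p^k})$ is $H^1(I,U_m/p^k)$, and
$H^0(I,U_m/p^k)$ is a quotient of $\cO(\B_m)^\times/p^k$. The latter groups
have surjective transition maps in $k$. So the kernel of
$\cT_m\to\cT_{m,\Cp}$ is $H^1(I,\widehat U_m)$.

For $m'>m$ the logarithm maps $U_{m'}$ to a bounded subset of the Banach
space $\cO(\B_{m,\Cp})/\Cp$, so it extends continuously to
$\widehat U_{m'}$. By Tate's theorem it induces
\[
H^1(I,\widehat U_{m'})\lra H^1(I,\cO(\B_{m,\Cp})/\Cp)=\cO(\B_m)/\Qb.
\]
In the limit this defines $\rho$. Equivariance and the formula for
$y\cup(f)$ are clear from the construction.

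Suppose that $\rho(\alpha)=0$, and let $a$ be a cocycle for $\alpha$ on
$\B_{m'}$. On $\B_m$ the cocycle $\log a$ is the coboundary of some function
$F$ vanishing at the origin. For large $N$ the exponential of $p^NF$
converges, and its coboundary is $a^{p^N}$. So $p^N\alpha$ vanishes in the
torsion-free group $\cT_m$. This holds for each $m$, and hence $\alpha=0$.
\end{proof}

Fix a cocycle $\lambda\colon\G\to1+\m$ representing $\omega_p$.

\begin{lem}\label{lem:rigid}
Let $b\in\Z_p$ and $F\in\cO(\B)$. If $gF-F-b\log\lambda_g$ is constant for
every $g\in\Sn$, then $b=0$ and $F$ is constant.
\end{lem}
\begin{proof}
The constants form a continuous homomorphism $\Sn\to\Qb$. It vanishes on the
kernel $\Sn^1$ of the reduced norm, because the Lie algebra of $\Sn^1$ is a
form of $\mathfrak{sl}_n$ and so is perfect. Since $n\geq2$, there is an
element $g$ of infinite order in $T\cap\Sn^1$. Evaluating at the origin,
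which $g$ fixes, we find $b\log g=0$. So $b=0$ and $F$ is
$\Sn^1$-invariant.

The period map of Gross and Hopkins~\cite{GH} is an \'etale
$\Sn$-equivariant map $\B\to\mathbb{P}^{n-1}$, where $\Sn$ acts linearly on
the target through a splitting of the division algebra. Near the origin we
may view $F$ as an analytic function on $\mathbb{P}^{n-1}$. It is killed by
the Lie algebra of $\Sn^1$, and hence by $\mathfrak{sl}_n(\Qb)$. These
vector fields span the tangent spaces, so $dF=0$ and $F$ is constant.
\end{proof}

Let $c\in H^2(\cX,\Z_p(1))$ be the image of $\omega_p$ under
$H^1(\G,h^1(\B))\to H^2(\cX,\Z_p(1))$.

\begin{prop}\label{prop:ball}
The spectral sequence~\eqref{eqn:ss} gives an injection
\[
H^2(\G,\Z_p)\oplus H^2(\G,1+\m)\lra H^3(\cX,\Z_p(1)).
\]
It sends $\chi\cup\zeta$ to $\chi\cup\zeta\cup(p)$ and $\eta\cup\omega_p$ to
$\eta\cup c$ for $\eta\in\Hom(\G,\Z_p)$. If $b\in\Z_p$ and $b\,y\cup c$ lies
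in its image, then $b=0$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:h1}, the row of $h^0(\B)$ vanishes and the source of our
map is $\mathrm{E}_2^{2,1}$. By Lemmas~\ref{lem:h2} and~\ref{lem:rigid}, the
group $\mathrm{E}_2^{0,2}=(\lim h^2(\B))^{\G}$ is zero. This gives the
injection, and the formulas follow from the module structure.

The image of $b\,y\cup c$ in $\mathrm{E}_2^{1,2}$ is represented by the
cocycle $g\mapsto\pm b\,y\cup(\lambda_g)$ with values in $\lim h^2(\B)$.
Continuous $H^1$ of the limit of a tower injects into $H^1$ of the tower. So
if $b\,y\cup c$ comes from $\mathrm{E}_2^{2,1}$, this cocycle is a
coboundary. Now apply $\rho$ and Lemma~\ref{lem:rigid}.
\end{proof}

\section{Drinfeld's symmetric space}\label{sec:drinfeld}

Put $J=\GL_n(\Z_p)$ and $\Pi=\Gal(\overline{\Q}_p/\Q_p)\times J$, so that
$\cX=[\HH_{\Cp}/\Pi]$. Let $\mathcal{L}$ be the profinite set of unimodular
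linear forms on $\Z_p^n$, and let $\HH_m$ be the affinoid on which
$|\ell(z)|\geq|p|^m\|z\|$ for all $\ell\in\mathcal{L}$. We write
\[
\cD=\Z_p[[\mathcal{L}/\Z_p^\times]]
\]
for the module of measures on the space of rational hyperplanes, and $\cD_0$
for the submodule of measures of total mass zero. We need two results.

First, Junger~\cite[sections~3, 5 and~6]{Junger} proves that
$\Pic(\HH_{m,\Cp})=0$, and that products of linear forms identify the units
on $\HH_{m,\Cp}$, modulo constants and principal units, with the divisors of
degree zero on $\mathcal{L}/\Z_p^\times$ modulo $p^{m+1}$. He also shows
that, for $m'$ large, the functions of norm less than one on $\HH_{m',\Cp}$
are uniformly as close to constants as we like on $\HH_{m,\Cp}$. Principal
units therefore contribute a pro-zero tower, and Kummer theory gives
pro-isomorphisms
\begin{equation}\label{eqn:junger}
h^0(\HH_{\Cp})\cong\Z_p(1),\qquad h^1(\HH_{\Cp})\cong\cD_0.
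\end{equation}

Second, by~\cite[theorem~1.1]{CDN} the group $H^b(\HH_{\Cp},\Z_p(b))$ is
zero for $b\geq n$. For $1\leq b<n$ it is the dual $\mathrm{Sp}_b^*$ of a
generalized Steinberg representation, with trivial Galois action. All we use
is that $\mathrm{Sp}_b^*$ is a saturated submodule of the $\Z_p$-valued
measures on a flag variety of positive dimension. The group $J$ acts
transitively on such a variety, and the finite quotients of this action have
cardinalities divisible by arbitrarily large powers of $p$. So there is no
non-zero invariant measure with values in $\Z_p$ or $\F_p$, and
\begin{equation}\label{eqn:haar}
(\mathrm{Sp}_b^*)^J=0=(\mathrm{Sp}_b^*/p)^J.
\end{equation}

\begin{lem}\label{lem:trunc}
The map $H^j(\Pi,\tau_{\leq1}\cC(\HH_{\Cp}))\to H^j(\cX,\Z_p(1))$ is an
isomorphism for $j\leq3$.
\end{lem}
\begin{proof}
We show that $\cC'=\tau_{\geq2}\cC(\HH_{\Cp})$ has no $\Pi$-cohomology in
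degrees at most $3$. By~\eqref{eqn:junger} the towers $h^0$ and $h^1$ are
Mittag-Leffler, so $H^b(R\lim\cC')=H^b(\HH_{\Cp},\Z_p(1))$ for $b\geq2$. In
particular, $M=\lim h^2(\HH_{\Cp})$ is $\mathrm{Sp}_2^*(-1)$, or zero if
$n=2$.

The complex $R\Gamma(\Pi,\cC')$ is the totalization over $a$ of the derived
limits of the locally constant functions $\Pi^a\to\cC'_m$. In the spectral
sequence of this totalization, the terms of total degree at most $3$ are
subquotients of
\[
M^\Pi,\qquad H^3(\HH_{\Cp},\Z_p(1))^\Pi,\qquad H^1(\Pi,M),
\]
where $M$ has the limit topology. The first two vanish by~\eqref{eqn:haar}.
The third embeds in the abstract group cohomology $H^1_{\mathrm{abs}}(\Pi,M)$.
As $M^J=0$, that group embeds in the Galois invariants of
$H^1_{\mathrm{abs}}(J,M)$. The latter $\Z_p$-module is torsion-free, since
$(M/p)^J=0$, and the Galois group acts on it by the inverse of the
cyclotomic character. So it has no non-zero invariants.
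\end{proof}

Let $\Qh$ be the $p$-completion of $\Q_p^\times$. Let $\cN$ be the quotient
of $\Z_p[[\mathcal{L}]]\oplus\Qh$ by the closure of the relations
$[a\ell]=[\ell]+(a)$ for $a\in\Z_p^\times$. Since
$\mathcal{L}\to\mathcal{L}/\Z_p^\times$ has a continuous section, there is
an exact sequence of $J$-modules
\begin{equation}\label{eqn:N}
0\lra\Qh\lra\cN\lra\cD\lra0.
\end{equation}
Let $\cN_0$ be the preimage of $\cD_0$.

\begin{lem}\label{lem:measures}
We have $H^j(J,\cD)=0$ for $j\leq n-1$. If $n=2$, then $H^2(J,\cD)$ is
finitely generated of rank one, it is torsion-free for odd $p$, and the
connecting map $H^2(J,\cD)\to H^3(J,\Qh)$ of~\eqref{eqn:N} is rationally
non-zero.
\end{lem}
\begin{proof}
A torsion-free compact $p$-adic Lie group is a Poincar\'e duality group of
its dimension, and its orientation character is the determinant of the
adjoint representation~\cite{Lazard,SW}. Apply this to the congruence
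subgroup $J_1=1+2pM_n(\Z_p)$. The determinant in question is trivial on $J$,
so there are natural $J$-equivariant isomorphisms
\[
H^j(J_1,-)\cong H_{n^2-j}(J_1,-)
\]
on pro-$p$ modules. By Shapiro's lemma, $H^j(J_1,\cD)$ is thus induced from
$H_{n^2-j}(Q,\Z_p)$, where $Q$ is the stabilizer of a hyperplane in $J_1$.
The group $Q$ has dimension $n^2-n+1$ and non-trivial orientation character,
so its homology with coefficients in $\Z_p$ vanishes in degrees
$\geq n^2-n+1$. Hence $H^j(J_1,\cD)=0$ for $j\leq n-1$. The same follows
for $J$, and moreover $H^n(J,\cD)=H^n(J_1,\cD)^J$.

Now let $n=2$. Then $H^2(J,\cD)$ is the group of invariants of the Borel
subgroup of $J$ in $H_2(Q,\Z_p)$. Write $Q=Q_1\ltimes Q_2$, where
$Q_1\cong\Z_p^2$ is diagonal and $Q_2\cong\Z_p$ is unipotent. We have
\[
H_2(Q,\Z_p)=H_2(Q_1,\Z_p)\oplus H_1(Q_1,Q_2).
\]
The first summand is $\Z_p$. The second is finite, and
$\operatorname{diag}(-1,1)$ acts on it by $-1$. So $H^2(J,\cD)$ is finitely
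generated of rank at most one, and torsion-free if $p$ is odd.

Let $s=\operatorname{diag}(1+2p,1)$ and $t=\operatorname{diag}(1,1+2p)$, and
let $\ell$ be the first coordinate function. The Dirac measure at $\ell$
sends $s\wedge t\in H_2(Q_1,\Z_p)$ to a class $e\in H_2(J_1,\cD)$.
Restricted to $Q_1$ and to this measure, the extension~\eqref{eqn:N} is
given by the character $Q_1\to\Qh$ by which $Q_1$ acts on $\ell$. So the
connecting map sends $e$ to $\pm t\otimes(1+2p)\in H_1(J_1,\Qh)$. The
logarithm of the determinant gives a $J$-invariant map from this group to
$\Qh$, under which $t\otimes(1+2p)$ has infinite order. The sum of the
conjugates of $e$ under $J/J_1$ is therefore a class in $H^2(J,\cD)$ whose
boundary has infinite order.
\end{proof}

By Lazard's comparison with Lie algebra cohomology, $H^1(J,\Z_p)\cong\Z_p$
and $H^2(J,\Z_p)$ is finite. For odd $p$ the abelianization of $J$ is
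$\Z_p^\times$, which has no $p$-torsion, and so $H^2(J,\Z_p)=0$. On the
Galois side, $H^1(\Q_p,\Z_p)$ has basis $\chi,y$, and the cohomology of
$\Z_p(1)$ is $\Qh$ in degree one and $\Z_p\cdot\chi\cup(p)$ in degree two,
and zero otherwise.

\begin{prop}\label{prop:drinfeld}
We have $H^1(\cX,\Z_p)=H^1(\Pi,\Z_p)\cong\Z_p^3$. There is a class $c_0$
with
\[
H^2(\cX,\Z_p(1))=H^2(\Pi,\Z_p(1))\oplus\Z_pc_0,
\]
and the map
\[
H^3(\Pi,\Z_p(1))\oplus H^1(\Pi,\Z_p)\lra H^3(\cX,\Z_p(1)),\qquad
(a,b)\longmapsto a+b\cup c_0,
\]
is injective with finite cokernel. It is bijective if $p$ is odd.
\end{prop}
\begin{proof}
The first claim follows from~\eqref{eqn:junger}, because $\cD_0^J=0$. By
Lemma~\ref{lem:trunc} we have, for $j\leq3$, the long exact sequence
\[
\cdots\lra H^j(\Pi,\Z_p(1))\lra H^j(\cX,\Z_p(1))\lra H^{j-1}(\Pi,\cD_0)
\xrightarrow{\ d\ }H^{j+1}(\Pi,\Z_p(1)).
\]
Lemma~\ref{lem:measures} shows that $H^j(\Pi,\cD)$ is zero for $j\leq1$ and
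is $H^2(J,\cD)$ for $j=2$. Let $\partial$ be the connecting map of
$0\to\cD_0\to\cD\to\Z_p\to0$. Then $H^0(\Pi,\cD_0)=0$ and
$H^1(\Pi,\cD_0)=\Z_p\cdot\partial(1)$, and there is an exact sequence
\begin{equation}\label{eqn:D0}
0\lra H^1(\Pi,\Z_p)\xrightarrow{\ \partial\ }H^2(\Pi,\cD_0)\lra H^2(J,\cD).
\end{equation}

The ratios $\ell/\ell'$ are units on $\HH$ defined over $\Q_p$, and the
tower $h^0(\HH)$ is pro-zero. So Kummer theory gives a map
$\cN_0[-1]\to\tau_{\leq1}\cC(\HH)\to\tau_{\leq1}\cC(\HH_{\Cp})$, up to
pro-isomorphism. It extends to a map of triangles
\[
\bigl(\Qh[-1]\to\cN_0[-1]\to\cD_0[-1]\bigr)\lra
\bigl(\Z_p(1)\to\tau_{\leq1}\cC(\HH_{\Cp})\to\cD_0[-1]\bigr).
\]
Let $c_0$ be the image of the class in $H^1(J,\cN_0)$ of the extension
$0\to\cN_0\to\cN\to\Z_p\to0$. It maps to $\pm\partial(1)$. This proves the
claim about $H^2$, and it shows that $H^3(\Pi,\Z_p(1))$ injects into
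$H^3(\cX,\Z_p(1))$.

The class $b\cup c_0$ maps to $\pm\partial(b)$. Our map is therefore
injective, and its cokernel is the kernel of $d$ on
$H^2(\Pi,\cD_0)/\partial H^1(\Pi,\Z_p)$. By~\eqref{eqn:D0} this quotient is
a submodule of $H^2(J,\cD)$, which is zero if $n\geq3$.

Let $n=2$, and choose a class in $H^2(J,\cD)$ whose boundary in
$H^3(J,\Qh)$ has infinite order. As $H^2(J,\Z_p)$ is finite, a non-zero
multiple of it lifts to $H^2(J,\cD_0)$. By the map of triangles, $d$ sends
the inflation of this lift to the image of its boundary under
$H^3(J,\Qh)\to H^4(\Pi,\Z_p(1))$. That map is rationally injective by the
K\"unneth formula. So $d$ is rationally non-zero on a submodule of
$H^2(J,\cD)$. By Lemma~\ref{lem:measures} its kernel there is finite, and
zero for odd $p$.
\end{proof}

\section{The algebraic Brauer group}\label{sec:units}

\begin{thm}\label{thm:alg}
The group $H^2(\G,\Fc^\times)$ is cyclic of order $q-1$, generated by
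$\chi\cup\bar\omega$. For odd $p$,
\[
H^2(\G,1+\m)=
\begin{cases}
0&\text{if }n=1,\\
\Z_p\cdot\chi\cup\omega_p\ \oplus\ \Z_p\cdot\zeta\cup\omega_p\cong\Z_p^2
 &\text{if }n\geq2.
\end{cases}
\]
For $p=2$ and $n\geq2$, these two classes span a free $\Z_2$-module of rank
two and of finite index in $H^2(\G,1+\m)$.
\end{thm}
\begin{proof}
The group $\Sn$ is an extension of $C$ by a pro-$p$ group. So
$H^2(\Sn,\Fc^\times)=0$, and $H^1(\Sn,\Fc^\times)=\Hom(C,\Fc^\times)$ is
cyclic of order $q-1$, generated by $\bar\omega$, with trivial action of
$\Zh$. Since $\Fc^\times$ has no higher $\Zh$-cohomology, the first claim
follows from the Hochschild-Serre spectral sequence. For $n=1$ and odd $p$
we have $1+\m\cong\W$ and $H^2(\G,\W)=H^2(\Z_p^\times,\Z_p)=0$.

From now on let $n\geq2$. The origin of $\B$ gives a map
$B(T\times I)\to\cX$. The classes $\chi$ and $y$ vanish on $T$, whereas
$\zeta$ is surjective on $T$. Also $\chi$ and $y$ are independent modulo $p$
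on $\cX$, by Proposition~\ref{prop:drinfeld}. So $\chi,y,\zeta$ is a basis
of $H^1(\cX,\Z_p)\cong\Z_p^3$.

Suppose that $p$ is odd. By the K\"unneth formula, $H^2(\Pi,\Z_p(1))$ is
spanned by products $b\cup(a)$ with $b\in H^1(\Pi,\Z_p)$ and
$a\in\Q_p^\times$. Similarly, $H^3(\Pi,\Z_p(1))$ is free of rank one,
generated by the product of $\chi\cup(p)$ with a generator of
$H^1(J,\Z_p)$. Up to a unit, this generator differs from $\zeta$ by a
combination of $\chi$ and $y$. As $H^3(\Q_p,\Z_p(1))=0$, the class
$\chi\cup\zeta\cup(p)$ generates $H^3(\Pi,\Z_p(1))$.

Write $c=\beta+rc_0$ with $\beta\in H^2(\Pi,\Z_p(1))$ and $r\in\Z_p$. We
claim that $r$ is a unit. Restrict to
\[
H^2(T\times I,\Z_p(1))=\Hom\bigl(T,\widehat{\Qb^\times}\bigr).
\]
Products $b\cup(a)$, and hence $\beta$, become homomorphisms with values in
$\Qh$. The class $c$ becomes the tautological homomorphism, up to sign. If
$p$ divided $r$, then $T$ would be contained in
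$\Q_p^\times\cdot(\Qb^\times)^p$. This is false for $1+pa$ when $a$ lifts an
element of $\F_q\smallsetminus\F_p$. So $r$ is a unit.

We may thus replace $c_0$ by $c$ in Proposition~\ref{prop:drinfeld}, and
$H^3(\cX,\Z_p(1))$ is free with basis
\begin{equation}\label{eqn:basis}
\chi\cup\zeta\cup(p),\qquad\chi\cup c,\qquad\zeta\cup c,\qquad y\cup c.
\end{equation}
By Proposition~\ref{prop:ball}, the image of
$H^2(\G,\Z_p)\oplus H^2(\G,1+\m)$ is exactly the span of the first three of
these classes. The first comes from the first summand, and the next two come
from the second. This proves the theorem for odd $p$.

For $p=2$, Proposition~\ref{prop:drinfeld} shows that $H^3(\cX,\Z_2(1))$ is
finitely generated, and the K\"unneth computations above hold after
inverting $2$. We have $r\neq0$, because no open subgroup of $T$ maps into
$\Qh$. So~\eqref{eqn:basis} is a rational basis. By
Proposition~\ref{prop:ball}, the finitely generated module $H^2(\G,1+\m)$
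has rank two, with rational basis $\chi\cup\omega_p$ and
$\zeta\cup\omega_p$.
\end{proof}

\section{The Brauer group of the $K(n)$-local sphere}\label{sec:main}

We shall use the classical fact that every extension of a torsion-free
abelian group by an abelian group of finite exponent splits.

\begin{thm}\label{thm:main}
Let $p$ be odd. Then $\Br_1\cong\Z/(2p-2)$, and for $n\geq2$
\[
\Br_n\cong\Z/(2p^n-2)\oplus\Z_p^2\oplus\kappa,
\]
where $\kappa$ is a $p$-group of finite exponent. Moreover:
\begin{enumerate}
\item If $2p>n^2$ and $(p,n)\neq(3,2)$, then $\kappa=0$, and $\Br_n$ is
generated by the algebras of Proposition~\ref{prop:cyclic}\,(1) and~(2).
\item If $n=p-1$, then $\kappa\neq0$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem~\ref{thm:split}, the invariant $w_1$ is defined on all of
$\Br_n$. Each algebra has a trivialization over $E^{hC}$, so the character
$w_1(A)$ vanishes on $C$. It then vanishes on $\Sn$, and so it is a multiple
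of $\chi$ modulo $2$. Let $a$ be the class of an algebra of type
$(\chi,S^1)$, which exists by Proposition~\ref{prop:cyclic}. By
Proposition~\ref{prop:symbol} we have $w_1(a)\neq0$, so $\Ker w_1$ has index
two. The class $2a$ has type $(\chi,S^2)$, and hence
\[
w_2(2a)=\pm(\chi\cup\bar\omega+\chi\cup\omega_p).
\]

Put $B=H^2(\G,1+\m)$. For every surjection $\eta\colon\G\to\Z_p$ there is an
algebra of type $(\eta,S^{2(q-1)})$, and its invariant $w_2$ is
$\pm(q-1)\eta\cup\omega_p$. Every non-zero element of $\Hom(\G,\Z_p)$ is an
integer multiple of a surjection, and $q-1$ is a $p$-adic unit. By
Theorem~\ref{thm:alg}, these invariants generate $B$. Together with
$w_2(2a)$ they generate $H^2(\G,E_0^\times)=\Z/(q-1)\oplus B$.

So $\Br_n/\kappa$ contains $B$, and the quotient is cyclic of order
$2(q-1)$, generated by $a$. As $B$ is uniquely divisible by $2(q-1)$, we get
$\Br_n/\kappa\cong\Z/(2q-2)\oplus B$. The extension by $\kappa$ splits,
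because $\kappa$ is a $p$-group of finite exponent and $B$ is torsion-free.
Theorem~\ref{thm:alg} and Proposition~\ref{prop:descent} now give all the
claims except~(2).

Let $n=p-1$, choose a subgroup $C_p\subseteq\Sn$ of order $p$, and put
$R=E_n^{hC_p}$. Heard, Mathew and Stojanoska~\cite{HMS} show that $\Pic(R)$
is cyclic of order $2p^2$, generated by $\Sigma R$. By Galois descent along
$R\to E_n$, this is also the $K(n)$-local Picard group. Beaudry, Goerss,
Hopkins and Stojanoska~\cite{BGHS} construct an invertible spectrum $P$ with
trivial Morava module for which
\[
P\wedge R\simeq\Sigma^{p^2+p}R\not\simeq R.
\]
Like every exotic element of the Picard group, $P$ has $p$-power
order~\cite[section~2.2]{BSSW2}. So there is an algebra $A$ of type
$(\zeta,P)$, and its class lies in $\kappa$ by
Proposition~\ref{prop:symbol}.

Suppose that $A$ has a trivialization $Y$ over $S$. The given trivialization
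over $S_\zeta$ is then $Z\wedge Y$ for an invertible $S_\zeta$-module $Z$,
and $\tau$ induces a $\psi$-semilinear equivalence $Z\to Z\wedge P$. Since
$p$ does not divide $n$, there is a central element
$z\in\Z_p^\times\subseteq\G$ with $\zeta(z)=1$. The character $\zeta$
vanishes on $C_p$ and on $\Zh$, so there is a map $S_\zeta\to R$, and it
intertwines $\psi$ and $z$. We obtain a $z$-semilinear equivalence
\[
R\wedge_{S_\zeta}Z\lra(R\wedge_{S_\zeta}Z)\wedge P.
\]
But $R\wedge_{S_\zeta}Z$ is a suspension of $R$, so it also has a
$z$-semilinear self-equivalence. It follows that $P\wedge R\simeq R$, a
contradiction. Hence $[A]\neq0$.
\end{proof}

\begin{thm}\label{thm:two}
Let $p=2$ and $n\geq2$. Then the subgroup $\Br(E/S)$ of $\Br_n$ is the
direct sum of $\Z_2^2$ and a group of finite exponent.
\end{thm}
\begin{proof}
The subgroup $\Ker w_1$ has finite index. As in the previous proof, the
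image of $w_2$ contains the $\Z_2$-span of $\chi\cup\omega_p$ and
$\zeta\cup\omega_p$. By Theorem~\ref{thm:alg}, the group $\Br(E/S)/\kappa$
therefore contains $\Z_2^2$ with finite index. So the torsion subgroup of
$\Br(E/S)$ has finite exponent. The quotient by it is torsion-free and
contains $\Z_2^2$ with finite index, so it is isomorphic to $\Z_2^2$, and
the extension splits.
\end{proof}

\begin{rem}
We have not used the algebra $(E_n^{hN}\langle C\rangle)^{hG}$ from the
proof of~\cite[theorem~10.1]{BRS}, where $G=\Gal(\F_q/\F_p)$ and
$B=E_n^{hN}$ is a $G\ltimes C$-Galois extension of $S$. In fact, $B$ is
$G$-equivariantly the base change of $B^{hG}$ to $B^{hC}$, and
$B\langle C\rangle\simeq\End_{B^{hC}}(B)$. So this algebra is
$\End_S(B^{hG})$, and its Brauer class is zero. The statement of that
theorem is nevertheless true, by Theorem~\ref{thm:main}.
\end{rem}

Two questions remain. One is to compute $\kappa$ for small primes, which
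involves the groups $H^s(\G,E_{s-2})$ and the differentials between them.
The other is whether $E$ splits every Azumaya algebra when $p=2$. The
sparseness used in Theorem~\ref{thm:split} is not available there.

\end{document}
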